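\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cb}{\bar c}

\title{Hamiltonian Cycles Have Certificates of $\Oh(n\log\log n)$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many nondeterministic bits does a polynomial-time algorithm need in order to find a Hamiltonian cycle in an $n$-vertex digraph? Writing the cycle down takes $\Theta(n\log n)$ bits, and guessing it succeeds with probability about $1/n!$. The problem of improving on this was raised by Paturi and Pudl\'ak in 2010.

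We show that $\Oh(n\log\log n)$ bits suffice. More generally, an optimal tour in an instance of the asymmetric \textsc{Traveling Salesman Problem} with integer costs of absolute value at most $W$ can be computed in deterministic polynomial time from $\Oh(n\log\log(nW))$ bits of advice. The advice mostly reveals approximate counts of the arcs that a hidden tour uses in adaptively chosen sets. Whether $\Oh(n)$ bits suffice remains open.
\end{abstract}

\section{Introduction}

Membership in NP guarantees that yes-instances have short proofs, but it does not say how short. A problem has \emph{certificates of $b$ bits} if there is a polynomial-time verifier that accepts an instance together with some $b$-bit string exactly when it is a yes-instance. Equivalently, the problem reduces in polynomial time to \textsc{Circuit-SAT} with $b$ input variables. W{\l}odarczyk~\cite{Wlo24} began a systematic study of this measure for parameterized problems, with \textsc{Subset Sum} as the central example.

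Certificate length also matters for exponential-time algorithms. Guessing a $b$-bit certificate gives a \emph{one-sided probabilistic polynomial-time} (OPP) algorithm with success probability $2^{-b}$. Paturi and Pudl\'ak~\cite{PP10} and Drucker, Nederlof, and Santhanam~\cite{DNS16} studied which exponential-time algorithms can be put in this form. Many algorithms based on branching or local search can. For dynamic programming and inclusion--exclusion no general conversion is known.

\paragraph{Guessing counts instead of solutions.}
Our certificates resemble the nondeterministic reductions of~\cite{Wlo24}. Such a reduction does not guess a solution. It guesses a few statistics of one, and any solution with the same statistics will do. For example, to pass from \textsc{Subset Sum} to a boolean linear program one guesses, for each binary digit, how many chosen items have this digit set. In other words, one guesses $|H\cap Q|$ for a hidden solution $H$ and a few sets $Q$.

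We guess similar counts for tours, and do so adaptively: each answer determines the next set $Q$. We continue until the answers guarantee so many tours that one of them is easy to describe.

\subsection{The problems under consideration}

\paragraph{Hamiltonian Cycle.}
A \emph{tour} of a digraph is a directed cycle through all its $n$ vertices. Dynamic programming finds one in time $2^n n^{\Oh(1)}$~\cite{Bel62,HK62}, yet the obvious certificate has $\Theta(n\log n)$ bits. Paturi and Pudl\'ak~\cite{PP10} pointed to Hamiltonicity as a case where OPP algorithms, with success probability about $1/n!$, lag far behind the best running times. They asked whether this can be improved to $c^{-n}$. To our knowledge even the following form of their problem has remained open.

\begin{question}\label{q:main}
Does \textsc{Hamiltonian Cycle} have certificates of $o(n\log n)$ bits, or at least an OPP algorithm with success probability $2^{-o(n\log n)}$?
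\end{question}

The difficulty lies in keeping the verifier polynomial. One can cut a tour into $g\le n/\log n$ segments, reveal their vertex sets and endpoints with $\Oh(n\log g)$ bits, and recover the segments in time $2^{\Oh(n/g)}n^{\Oh(1)}$. This is polynomial only for $g=\Omega(n/\log n)$, where the certificate again has $\Theta(n\log n)$ bits.

Very recently, Koana, Kumabe, and Nederlof~\cite{KKN26} and the paper~\cite{After26} solved directed Hamiltonicity in subexponential time. Both works pass through digraphs of polylogarithmic average degree, in which a tour has a description of $\Oh(n\log\log n)$ bits. However, they have subexponential time at their disposal. We are not aware of a way to obtain a polynomial-time verifier from them, and we do not use their results.

\paragraph{Traveling Salesman.}
We work with the weighted and asymmetric version of the problem.

\medskip
\noindent\fbox{\begin{minipage}{0.96\linewidth}
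\textsc{Traveling Salesman Problem (TSP)}\\
\textbf{Input:} A simple digraph $G$ with $n\ge2$ vertices, an integer $W\ge 2$, and an integer cost $c_e\in[-W,W]$ for each arc $e$.\\
\textbf{Task:} Find a tour of minimum total cost.
\end{minipage}}

\subsection{Our contribution}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that takes an instance of \textsc{TSP} and a binary string $y$, and either outputs a tour or rejects. If $G$ has a tour, then for some $y$ of length $\Oh(n\log\log(nW))$ the output is a tour of minimum cost.
\end{theorem}

This answers Question~\ref{q:main} in the affirmative.

\begin{corollary}\label{cor:main}
\textsc{Hamiltonian Cycle} and \textsc{Hamiltonian Path}, in both directed and undirected graphs, have certificates of $\Oh(n\log\log n)$ bits. They have OPP algorithms that output a solution with probability $(\log n)^{-\Oh(n)}$. The same holds for \textsc{TSP} with costs bounded by $2^{(\log n)^{\Oh(1)}}$.
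\end{corollary}

For the unweighted problems, set all costs to zero, replace each undirected edge by two opposite arcs, and in the case of paths add a vertex adjacent to all others in both directions. The OPP algorithm chooses $y$ at random. We stress that we do not reach the bound $c^{-n}$ of~\cite{PP10}. The gap in the exponent drops from $\log n$ to $\log\log n$.

\paragraph{Outline of the proof.}
The algorithm maintains a matrix $X$ of arc weights, which serves as its estimate of a hidden optimal tour $H$. Whenever $X$ has a large entry or a sparse cut, the algorithm asks whether $H$ uses many of the arcs involved. Most answers bring $X$ closer to $H$ in relative entropy. There are $n\,\mathrm{polylog}(nW)$ such answers and only $\Oh(n)$ others, so the whole dialogue compresses to $\Oh(n\log\log(nW))$ bits.

When there is nothing left to ask, $X$ is a disjoint union of nearly doubly stochastic expanders with small entries. We prove that the arcs of $H$ inside such an expander can be replaced by a matching with a short description, no matter how the rest of the tour runs. The same exchange argument, combined with the optimality of $H$, lets us reduce the costs until all matchings inside an expander are equally good.

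\paragraph{Origin of the techniques.}
The updates of $X$ combine multiplicative weights~\cite{AHK12}, used to obtain a regular structure as in~\cite{TTV09}, with matrix scaling~\cite{LSW00} and recursive splitting along sparse cuts~\cite{KVV04}. The exchange argument rests on Proposition~\ref{prop:tour}, a directed and weighted relative of the theorem of Brada\v{c} and Janzer~\cite{BJ26} on Hamiltonicity of regular sublinear expanders. Its proof follows a known pattern: switches built from even cycles, as in the sorting networks of~\cite{KLOP14,HMMP25}, and matchings between random layers, as in~\cite{HMMP25,FHMV25}. We prove it in full because we need control over the cost of the tour and the length of its description. Our contribution is the certificate scheme, which reduces an arbitrary instance to this situation.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the standard tools. Section~\ref{sec:tour} constructs tours in expanders, and Section~\ref{sec:cert} proves Theorem~\ref{thm:main}. Two lemmas marked with ($\bigstar$) are proved in the appendix.

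\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. A \emph{cycle cover} of a digraph is a set of arcs in which every vertex has in-degree and out-degree one.

\paragraph{Matrices.}
A \emph{line} of a matrix is a row or a column. For sets $S$ of rows and $T$ of columns, $X[S,T]$ is the corresponding submatrix and $X(S,T)$ is the sum of its entries. Likewise, $X(Q)$ is the sum of the entries at a set $Q$ of positions. We put $\ip cX=\sum_e c_eX_e$. The spectral norm is $\|X\|$, and $\|X\|_1=\sum_e|X_e|$. The letter $J$ denotes the doubly stochastic matrix of the appropriate order whose entries are all equal.

The next lemma consists of the max-flow min-cut theorem and Birkhoff's theorem, see~\cite{Sch86}.

\begin{lemma}\label{lem:flow}
Let $Y$ be a nonnegative $t\times t$ matrix and let $\lambda>0$. If $\lambda Y(S,T)\ge|S|+|T|-t$ for all sets $S$ of rows and $T$ of columns, then there is a doubly stochastic matrix $Y'$ with $Y'\le\lambda Y$ entrywise. Every doubly stochastic matrix is a convex combination of permutation matrices.
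\end{lemma}

\paragraph{Expansion.}
We view a nonnegative $m\times m$ matrix $X$ also as a weighted bipartite graph whose $2m$ \emph{nodes} are its lines and whose edges are its positive entries. For a set $S$ of nodes, $\partial S$ is the set of edges leaving $S$. Let $h(X)=\min_{1\le|S|\le m}X(\partial S)/|S|$.

\begin{lemma}[Leighton and Rao~\cite{LR99}]\label{lem:LR}
There are a constant $C_0$ and a deterministic polynomial-time algorithm that, given a nonnegative rational $m\times m$ matrix $X$, finds a set $S$ of nodes with $1\le|S|\le m$ and $X(\partial S)/|S|\le C_0\log(2m)\cdot h(X)$.
\end{lemma}

\begin{lemma}[Cheeger's inequality~\cite{SJ89}]\label{lem:cheeger}
If $X$ is doubly stochastic of order at least $2$, then $\|X-J\|\le1-h(X)^2/2$.
\end{lemma}

Here $\|X-J\|$ is the second singular value of $X$, which is the second largest eigenvalue of the random walk on its bipartite graph.

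\paragraph{Concentration.}
Besides the usual Chernoff bounds we use their matrix form.

\begin{lemma}[Tropp~\cite{Tro12}]\label{lem:chernoff}
Let $Z_1,Z_2,\dots,Z_r$ be independent positive semidefinite random matrices of order at most $m$, with $\|Z_i\|\le R$ and $\|\sum_i\Ex Z_i\|\le\mu$. For $\delta\in(0,1]$ we have $\Pr[\|\sum_iZ_i\|\ge(1+\delta)\mu]\le m\exp(-\delta^2\mu/(3R))$.
\end{lemma}

\section{Tours in expanders}\label{sec:tour}

\begin{definition}
Let $K$ be a positive integer and $|V|=m$. A doubly stochastic matrix $X\in\mathbb R^{V\times V}$ is \emph{$K$-mixing} if $m\le2^K$, all entries of $X$ are at most $K^{-24}$, and $\|X-J\|\le1-1/K$. We denote by $G_X$ the digraph on $V$ whose arcs are the positive entries of $X$.
\end{definition}

\begin{proposition}\label{prop:tour}
Let $K$ exceed a suitable absolute constant and let $X$ be $K$-mixing.
\begin{enumerate}
\item[(a)] For all costs $c\in[0,1]^{V\times V}$, the digraph $G_X$ has a tour of cost at most $\ip cX+m/K$.
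\item[(b)] There is a string of $\Oh(m\log K)$ bits from which a fixed polynomial-time algorithm, given $K$ and any digraph on $V$ that contains $G_X$, computes a tour of that digraph.
\end{enumerate}
\end{proposition}

Throughout this section $K$ is sufficiently large and
\[
d=K^{24},\quad \ell=2K^2,\quad \eps=K^{-3},\quad t=\lceil m/K^8\rceil,\quad q=t/m,\quad \rho=1-1/K,\quad E=X-J.
\]
Since $m\ge d$, we have $K^{-8}\le q\le2K^{-8}$. A set $Z\subseteq V$ is \emph{$p$-sparse} if $X(v,Z)\le p$ and $X(Z,v)\le p$ for every $v\in V$. Summing over $v$ shows that then $|Z|\le pm$.

A \emph{step matrix} is $X$ or $X\T$. A product $P$ of $s\ge1$ step matrices is doubly stochastic and has the following properties.
\begin{enumerate}
\item[(P1)] All entries of $P$ are at most $1/d$.
\item[(P2)] If $Z$ is $p$-sparse, then $P(v,Z)\le p$ and $P(Z,v)\le p$ for every $v$.
\item[(P3)] If $s\ge\ell$, then all entries of $P$ lie in $[\frac1{2m},\frac3{2m}]$.
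\end{enumerate}
The first two hold because multiplication by a doubly stochastic matrix takes averages. The third follows from $\|P-J\|\le\rho^\ell\le e^{-2K}\le\frac1{2m}$.

A \emph{pattern} is a sequence $(X_1,\dots,X_r)$ of step matrices with $r\in\{4\ell,4\ell+1\}$. A walk $w_0,\dots,w_r$ \emph{follows} it if $X_s(w_{s-1},w_s)>0$ for each $s$. We first show that many pairs of vertices can be connected by disjoint walks.

\begin{lemma}\label{lem:link}
Let $K/d\le p\le1/(1600\ell^2)$ and let $Z$ be $p$-sparse. Consider requests $(u_i,v_i,\pi_i)$, where $u_i,v_i\in Z$ and $\pi_i$ is a pattern. Suppose that the $u_i$ are pairwise distinct, the $v_i$ are pairwise distinct, and at most two different patterns occur. We allow $u_i=v_i$.

Then there are walks from $u_i$ to $v_i$ following $\pi_i$ whose inner vertices lie outside $Z$ and are all distinct, both within a walk and between walks. Moreover, $Z$ together with these vertices is $500\ell p$-sparse.
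\end{lemma}

\begin{proof}
For a request $(u,v,(X_1,\dots,X_r))$, write $P_s=X_1\cdots X_s$ and $Q_s=X_{s+1}\cdots X_r$. Choose a walk from $u$ to $v$ with probability $\prod_sX_s(w_{s-1},w_s)/P_r(u,v)$. For $0<s<r$, one of $s$ and $r-s$ is at least $\ell$, so (P3) gives
\begin{equation}\label{eq:bridge}
\Pr[w_s=w]=\frac{P_s(u,w)\,Q_s(w,v)}{P_r(u,v)}\le3\bigl(P_s(u,w)+Q_s(w,v)\bigr).
\end{equation}
There are at most $4\ell$ inner positions. By (P2), some inner vertex lies in $Z$ with probability at most $24\ell p$.

Next, let $0<s<s'<r$ and $R=X_{s+1}\cdots X_{s'}$. Then
\[
\Pr[w_s=w_{s'}]=\sum_w\frac{P_s(u,w)\,R(w,w)\,Q_{s'}(w,v)}{P_r(u,v)}\le\frac3d .
\]
Indeed, one of the three products has at least $\ell$ factors, so its entry is at most $3P_r(u,v)$. Of the other two, bound one by (P1) and keep one different from $R$, which sums to $1$ over $w$. Hence, with probability at least $1-24\ell p-24\ell^2/d\ge1/2$, the inner vertices are distinct and avoid $Z$.

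Condition each walk on this event, choose the walks independently, and let $\Omega_i$ be the set of inner vertices of the $i$-th walk. Sum \eqref{eq:bridge} over the requests with a common pattern using (P2), and then over the positions and the two patterns. Conditioning costs a factor of $2$, so for every $w$ we get
\begin{equation}\label{eq:load}
\sum_i\Pr[w\in\Omega_i]\le\lambda:=96\ell p.
\end{equation}
In particular, $\sum_{j\ne i}\Pr[\Omega_i\cap\Omega_j\ne\emptyset]\le4\ell\lambda\le1/4$ for every $i$.

We continue as in the proof of the Lov\'asz Local Lemma and the analysis of its conditional distribution~\cite{HSS11}. Let $f(I)$ be the probability that the sets $\Omega_i$, $i\in I$, are pairwise disjoint. We claim that $f(I)\ge f(I-i)/2$ for $i\in I$. By independence and induction on $|I|$,
\[
f(I)\ge f(I-i)-\sum_{j\in I-i}\Pr[\Omega_i\cap\Omega_j\neq\emptyset]\,f(I-i-j)\ge f(I-i)\bigl(1-2\cdot\tfrac14\bigr).
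\]
So the event $\mathcal D$ that all the sets are disjoint has positive probability. Let $z_i\ge0$ be a function of $\Omega_i$, and let $\bar I$ be the set of requests outside $I$. Then
\begin{equation}\label{eq:moment}
\Ex\Bigl[\prod_{i\in I}z_i\Bigm|\mathcal D\Bigr]\le\frac{f(\bar I)}{\Pr[\mathcal D]}\prod_{i\in I}\Ex z_i\le\prod_{i\in I}2\,\Ex z_i .
\end{equation}

Fix $v\in V$ and put $F_i=X(v,\Omega_i)$ and $\theta=d/(4\ell)$. We have $\theta F_i\le1$, and $\sum_i\Ex F_i\le\lambda$ by~\eqref{eq:load}. Take $z_i=e^{\theta F_i}-1\le2\theta F_i$. Expanding $\prod_i(1+z_i)$ and using \eqref{eq:moment} yields $\Ex[\exp(\theta\sum_iF_i)\mid\mathcal D]\le e^{4\theta\lambda}$. Therefore
\[
\Pr\Bigl[\sum_iF_i\ge5\lambda\Bigm|\mathcal D\Bigr]\le e^{-\theta\lambda}=e^{-24pd}\le e^{-24K}<\frac1{2m}.
\]
The same holds for $F_i=X(\Omega_i,v)$. By a union bound, some outcome in $\mathcal D$ makes $\bigcup_i\Omega_i$ a $5\lambda$-sparse set. Finally, $p+5\lambda\le500\ell p$.
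\end{proof}

Most vertices will be covered by matchings between random sets of size $t$. Call a $t$-element set $T$ \emph{balanced} if $X(v,T)$ and $X(T,v)$ lie in $[(1-\eps)q,(1+\eps)q]$ for every $v\in V$. Call a pair $(S,T)$ of disjoint balanced sets \emph{regular} if $\|E[S,T]\|\le(1+\eps)q\rho$.

\begin{lemma}[$\bigstar$]\label{lem:sample}
Let $U\subseteq V$ be such that $V\setminus U$ is $(\eps/4)$-sparse. Let $M$ be a matrix with at most $m$ rows and with columns indexed by $V$. Suppose that each column has squared Euclidean norm at most $1/d$, and that $\|M\|^2\le\nu$ for some $\nu\ge q/2$. Then, with probability at least $1-m^{-4}$, a uniformly random $t$-element set $T\subseteq U$ is balanced and satisfies $\|M[\cdot,T]\|^2\le(1+\eps)q\nu$.
\end{lemma}

\begin{lemma}[$\bigstar$]\label{lem:match}
If $(S,T)$ is regular and $c\ge0$, then $G_X$ contains a perfect matching from $S$ to $T$ of cost at most $(1+20\eps K)\,q^{-1}\ip{c[S,T]}{X[S,T]}$.
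\end{lemma}

Call a balanced set $T$ \emph{typical} if $\|E[T,\cdot]\|^2$ and $\|E[\cdot,T]\|^2$ are at most $(1+\eps)q\rho^2$. Every line of $E$ has squared norm at most $1/d$. Thus Lemma~\ref{lem:sample} has two consequences for a random $t$-element subset $T$ of a set $U$ as in that lemma.
\begin{enumerate}
\item[(S1)] The set $T$ is typical with probability at least $1-2m^{-4}$. Take $M=E$ and $M=E\T$, with $\nu=\rho^2$.
\item[(S2)] If $S$ is typical and disjoint from $U$, then each of the pairs $(S,T)$ and $(T,S)$ is regular with probability at least $1-m^{-4}$. Take $M=E[S,\cdot]$ or $M=E[\cdot,S]\T$, with $\nu=(1+\eps)q\rho^2$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:tour}]
By (S1) with $U=V$, there are three disjoint typical sets $I$, $O$, and $A$. Discard one vertex of $A$. The set $Z_0=I\cup O\cup A$ is $6q$-sparse.

\medskip\noindent\emph{Switches.}
Apply Lemma~\ref{lem:link} to $Z_0$, requesting from every vertex of $A$ a closed walk with the pattern $(X\T,X,\dots,X\T,X)$ of length $4\ell$. We obtain $t-1$ disjoint sequences $b_1,a_1,b_2,a_2,\dots,b_g,a_g$, where $g=2\ell$ is even. In each of them, $a_i\to b_i$ and $a_i\to b_{i+1}$ are arcs of $G_X$, with indices modulo $g$. Together with $Z_0$ their vertices form a $3000\ell q$-sparse set $Z_1$.

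Suppose that we add to such a sequence new disjoint directed paths $b_i\leadsto a_{i+1}$ for $2\le i\le g-1$. We call the result a \emph{switch}. Its vertices can be covered by two disjoint paths in two ways:
\begin{align*}
\text{state 0:}\quad& a_1\to b_1, && a_2\to b_2\leadsto a_3\to b_3\leadsto\dots\leadsto a_g\to b_g;\\
\text{state 1:}\quad& a_1\to b_2\leadsto a_3\to b_4\leadsto\dots\leadsto a_{g-1}\to b_g, && a_2\to b_3\leadsto a_4\to b_5\leadsto\dots\leadsto a_g\to b_1 .
\end{align*}
We refer to the two paths of state 0 as the first and the second \emph{strand}. If the strands lie on different cycles of a cycle cover, then changing to state 1 merges these two cycles and affects no other.

\medskip\noindent\emph{The ladder.}
We want disjoint paths $R_1,\dots,R_t$ from $I$ to $O$. The path $R_j$ should traverse the second strand of switch $j-1$, if $j>1$, and then the first strand of switch $j$, if $j<t$. We obtain the paths inside the switches and all the connections between them from one more application of Lemma~\ref{lem:link}. It is applied to $Z_1$, with patterns consisting of $X$ only. Every vertex starts at most one requested path and ends at most one, and $3000\ell q=\Oh(K^{-6})$ is small enough for the lemma.

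Let $Z_2$ be the vertex set of $R_1,\dots,R_t$, which we call the \emph{ladder}. There are at least $t$ requests. We give length $4\ell+1$ to between $0$ and $t-1$ of them, and length $4\ell$ to the others, so that $t$ divides $m-|Z_2|$. The set $Z_2$ is $p$-sparse for $p=500\ell\cdot3000\ell q=\Oh(K^{-4})$. In particular, it is $(\eps/8)$-sparse.

\medskip\noindent\emph{Layers.}
Partition $V'=V\setminus Z_2$ uniformly at random into sets $V_1,\dots,V_L$ of size $t$. Note that $L\le K^8$. Put $V_0=O$ and $V_{L+1}=I$.

Each $V_i$ with $1\le i\le L$ is a uniform subset of $V'$, so (S1) applies to it, and (S2) applies to the pairs $(O,V_1)$ and $(V_L,I)$. For $1\le i<L$, condition on a typical $V_i$. Then $V_{i+1}$ is a uniform subset of $V'\setminus V_i$, whose complement is $(\eps/4)$-sparse, so (S2) applies again. Hence all pairs $(V_i,V_{i+1})$, $0\le i\le L$, are regular with probability at least $1-3(L+1)m^{-4}\ge1-1/m$.

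Let $\Gamma=q^{-1}\sum_{i=1}^{L-1}\ip{c[V_i,V_{i+1}]}{X[V_i,V_{i+1}]}$. An ordered pair of distinct vertices of $V'$ contributes to this sum with probability $\frac{(L-1)t^2}{Lt(Lt-1)}\le\frac1L$. Thus $\Ex\Gamma\le\ip cX/(qL)\le\ip cX/(1-\eps/8)$. As $\Gamma\ge 0$, we can fix a partition in which all the pairs are regular and $\Gamma\le(1+\eps)\ip cX$.

\medskip\noindent\emph{The tour.}
Take the matchings from $V_i$ to $V_{i+1}$, $0\le i\le L$, provided by Lemma~\ref{lem:match}. Together with $R_1,\dots,R_t$ they form a cycle cover. The matchings only lead forward through the layers, so every cycle contains some $R_j$.

For $j=1,\dots,t-1$, change switch $j$ to state 1 if its strands currently lie on different cycles. Cycles only merge in this process. After step $j$ the vertices of $R_j$ and $R_{j+1}$ lie on one cycle, so we end with a tour.

At most $\eps m$ arcs of the tour have their tail in $Z_2\cup V_L$. The other arcs belong to the matchings with $1\le i<L$. Since $\ip cX\le m$, the cost is at most
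\[
(1+20\eps K)(1+\eps)\ip cX+\eps m\le\ip cX+25\eps Km\le\ip cX+m/K.
\]
This proves (a).

For (b), run the construction with $c=0$. The string gives the number of requests of length $4\ell+1$, which we take to be the first ones in a fixed order. It then lists the vertices of the ladder. These are at most $m/K$ vertices of at most $K$ bits each. Finally, it gives the layer of each remaining vertex, using $\Oh(\log K)$ bits per vertex. The algorithm finds arbitrary perfect matchings between consecutive layers and sets the switches as above. The argument that this produces a tour does not depend on which matchings are used.
\end{proof}

\section{Certificates for tours}\label{sec:cert}

We now prove Theorem~\ref{thm:main}. Let $\Lambda_0$ be a sufficiently large integer constant, and set
\[
\Lambda=\lceil\log(nW)\rceil+\Lambda_0,\qquad K=\Lambda^7,\qquad D=2K^{24},\qquad \xi=\frac1{34n^2K},\qquad \eta=\frac1{8\Lambda^2}.
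\]
Fix a tour $H$ of minimum cost. We describe a deterministic procedure that asks questions about $H$, and we analyze it assuming truthful answers. Afterwards we encode the answers in the string $y$.

\paragraph{The state.}
Every vertex gives rise to one row and one column, and an arc $(u,v)$ is the position in row $u$ and column $v$. The procedure maintains a set $F$ of \emph{fixed} arcs and a nonnegative matrix $X$. The arcs $e$ with $X_e>0$ are \emph{live}. To \emph{fix} an arc $(u,v)$ is to add it to $F$ and remove row $u$ and column $v$ from $X$. To \emph{delete} an arc is to set its entry to zero. We fix only arcs of $H$ and delete only arcs outside $H$. Thus $H\setminus F$ is always a perfect matching of the remaining rows and columns, and it consists of live arcs.

A \emph{block} is a connected component of the bipartite graph of $X$. Because of the matching $H\setminus F$, every block $B$ has equally many rows and columns. We write $X_B$ for its submatrix and $H_B$ for the arcs of $H$ in it.

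Each live arc has a \emph{reduced cost} $\cb_{uv}=c_{uv}-\alpha_u-\beta_v$, where $\alpha_u$ and $\beta_v$ are integers. Only the reduced costs are stored. Each block has an integer \emph{level} $\Delta\ge0$ such that $|\cb_e|\le\Delta$ for all its live arcs. When a block falls apart, its parts inherit the level. Initially $F=\emptyset$, $X_e=1/n$ for all arcs of $G$, $\cb=c$, and all levels equal $W$.

\paragraph{The rules.}
The basic operation is $\mathsf{probe}(Q,b)$, where $Q$ is a set of live arcs and $X(Q)\le b$. It asks whether $|H\cap Q|>3b$. If so, it doubles all entries in $Q$. Otherwise the probe \emph{resolves}: it asks for the list of arcs in $H\cap Q$, deletes the other arcs of $Q$, and fixes the listed ones.

The procedure repeatedly applies the first applicable rule below, breaking ties in a fixed way.

\begin{description}
\item[Rule 1 (scaling).] Suppose that a line has sum $r$ with $|r-1|>2\xi$. Multiply it by $1+\xi$ if $r<1$, and divide it by $1+\xi$ otherwise.

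\item[Rule 2 (large entry).] Suppose that $X_e>1/D$. Ask whether $e\in H$. If so, fix $e$; we again say that the question \emph{resolves}. Otherwise delete $e$.

\item[Rule 3 (sparse cut).] Suppose that for some block $B$ the algorithm of Lemma~\ref{lem:LR}, run on $X_B$, returns a set $S$ with $X(\partial S)\le|S|/\Lambda^2$. Call $\mathsf{probe}(\partial S,|S|/\Lambda^2)$.

\item[Rule 4 (costs).] Suppose that a block $B$ with $m$ rows has level $\Delta\ge1$. Compute integers $\alpha'_u,\beta'_v$ that minimize
\[
\Phi=\sum_{e\text{ in }B}X_e\,|\cb'_e|,\qquad\text{where }\cb'_{uv}=\cb_{uv}-\alpha'_u-\beta'_v .
\]
\begin{enumerate}
\item[(a)] If $\Phi\le\Delta m/\Lambda^2$, let $Q$ be the set of live arcs of $B$ with $|\cb'_e|>\Delta/2$, and call $\mathsf{probe}(Q,2m/\Lambda^2)$. If the probe resolves, replace $\cb$ by $\cb'$ and $\Delta$ by $\lfloor\Delta/2\rfloor$ in what remains of $B$.
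\item[(b)] Otherwise multiply every live entry $X_e$ of $B$ by $1-\eta\,\cb_e/\Delta$.
\end{enumerate}
\end{description}

In Rule 4(a) we have $X(Q)\le2\Phi/\Delta\le 2m/\Lambda^2$, as the probe requires. Minimizing $\Phi$ over the reals is a linear program with a totally unimodular matrix and an integral right-hand side. So it has an integral optimum, which can be found in polynomial time~\cite{Sch86}. Linear programming duality gives
\begin{equation}\label{eq:dual}
\Phi=\max\bigl\{\ip{\cb}{Z}: \text{all line sums of $Z$ are zero and } |Z|\le X_B\text{ entrywise}\bigr\}.
\end{equation}

We begin the analysis by showing that the first three rules produce expanders.

\begin{lemma}\label{lem:block}
Suppose that Rules 1--3 do not apply. Let $B$ be a block, and let $Z$ be a matrix with zero line sums and $|Z|\le X_B/2$ entrywise. Then there is a doubly stochastic matrix $X'$, supported on the live arcs of $B$, with entries at most $K^{-24}$, such that $\|X'-J\|\le1-1/K$ and $\|X'-(X_B+Z)\|_1\le1/K$.
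\end{lemma}

\begin{proof}
Let $B$ have $m$ rows and put $Y=X_B+Z$. The line sums of $Y$ lie in $[1-2\xi,1+2\xi]$. If $k=|S|+|T|-m\ge1$, then
\[
Y(S,T)\ge(1-2\xi)|S|-(1+2\xi)(m-|T|)\ge k-4\xi n\ge(1-4\xi n)k.
\]
Lemma~\ref{lem:flow} gives a doubly stochastic $X'\le(1+8\xi n)Y$. Its entries are at most $(1+8\xi n)\cdot\frac3{2D}\le K^{-24}$. The positive entries of $X'-Y$ sum to at most $16\xi n^2$, and the total sums of $X'$ and $Y$ differ by at most $2\xi n$. Hence $\|X'-Y\|_1\le34\xi n^2=1/K$.

Since Rule 3 does not apply and $\log(2m)\le\Lambda$, we have $h(X_B)\ge1/(C_0\Lambda^3)$. Therefore $h(X')\ge h(X_B)/2-1/K\ge1/(4C_0\Lambda^3)$. By Lemma~\ref{lem:cheeger}, $\|X'-J\|\le1-1/(32C_0^2\Lambda^6)\le1-1/K$.
\end{proof}

\paragraph{Exchanging the arcs of a block.}
Let $C$ be a cycle cover of $G$ consisting of $F$ and live arcs. Let $B$ be a block with rows $T$ and columns $U$, viewed as sets of vertices. The arcs of $C$ in $B$ form a perfect matching from $T$ to $U$. Removing them breaks the cycles that meet $T$ into paths, possibly of length zero. Each path starts in some $v\in U$ and ends in a vertex $\varphi(v)\in T$, and $\varphi\colon U\to T$ is a bijection.

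Let $B/C$ be the digraph on $T$ with an arc $(u,\varphi(v))$ for each live arc $(u,v)$ of $B$. We will use two observations.
\begin{enumerate}
\item[(E1)] A tour of $B/C$ corresponds to a perfect matching $N$ of live arcs in $B$. Replacing the arcs of $C$ in $B$ by $N$ merges all the cycles that meet $T$ into one and leaves the other cycles intact. The merged cycle contains $T\cup U$.
\item[(E2)] Permuting the columns of a matrix does not change its distance from $J$. So after renaming each column $v$ to $\varphi(v)$, the matrix $X'$ from Lemma~\ref{lem:block} is $K$-mixing, and $G_{X'}$ is contained in $B/C$.
\end{enumerate}

We measure progress by the relative entropy of $H\setminus F$ with respect to $X$:
\[
\Psi=\sum_{e\text{ live},\ e\notin H}X_e\;+\sum_{e\in H\setminus F}\bigl(X_e-1-\ln X_e\bigr).
\]
Every term is nonnegative, and initially $\Psi\le n\ln n\le n\Lambda$.

\begin{lemma}\label{lem:potential}
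No rule increases $\Psi$. Rule 1 decreases it by at least $\xi^2/2$, a question that does not resolve decreases it by at least $1/D$, and Rule 4(b) decreases it by at least $\eta^2$.
\end{lemma}

\begin{proof}
Fixing and deleting arcs only remove terms from $\Psi$. A deletion in Rule 2 removes a term larger than $1/D$. A probe that does not resolve changes $\Psi$ by $X(Q)-|H\cap Q|\ln2\le b-3b\ln2\le-b$, and $b\ge\Lambda^{-2}\ge1/D$.

Every line contains exactly one arc of $H$. So Rule 1 changes $\Psi$ by $\xi r-\ln(1+\xi)\le-\xi^2$ if $r<1-2\xi$. If $r>1+2\xi$, the change is $-\frac{\xi r}{1+\xi}+\ln(1+\xi)\le-\frac{\xi^2}{1+\xi}$.

It remains to consider Rule 4(b), where we use the optimality of $H$. Let $Z^*$ attain the maximum in \eqref{eq:dual}, and apply Lemma~\ref{lem:block} with $Z=-Z^*/2$. The resulting matrix satisfies
\[
\ip{\cb}{X'}\le\ip{\cb}{X_B}-\Phi/2+\Delta/K.
\]
By (E2) with $C=H$, we may apply Proposition~\ref{prop:tour}(a) to $X'$. We give each live arc the cost $(\cb_e+\Delta)/(2\Delta)\in[0,1]$ and every other pair the cost $0$. This yields a perfect matching $N$ in $B$ with $\cb(N)\le\ip{\cb}{X'}+2\Delta m/K$. By (E1), the set $(H\setminus H_B)\cup N$ is a tour of $G$, so $c(H_B)\le c(N)$. Both matchings cover the same rows and columns, hence also $\cb(H_B)\le\cb(N)$. As $\Phi>\Delta m/\Lambda^2$, we obtain
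\[
\cb(H_B)\le\ip{\cb}{X_B}-\frac{\Delta m}{2\Lambda^2}+\frac{3\Delta m}K\le\ip{\cb}{X_B}-2\eta\Delta m .
\]
Finally, $-\ln(1-x)\le x+x^2$ for $|x|\le1/2$. So the update changes $\Psi$ by at most
\[
\frac\eta\Delta\bigl(\cb(H_B)-\ip{\cb}{X_B}\bigr)+\eta^2m\le-\eta^2m.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:count}
At most $3n$ questions resolve, and the probes list at most $12n/\Lambda$ arcs in total.
\end{lemma}

\begin{proof}
Rule 2 resolves at most $n$ times, since it fixes an arc of $H$ each time.

Suppose that Rule 3 resolves for a set $S$. Afterwards, the block of every surviving node of $S$ has at most half of its previous size. Blocks never grow, so each of the $2n$ nodes lies in at most $\log(2n)\le\Lambda$ such sets. Thus $\sum|S|\le2n\Lambda$, and these probes list at most $3\sum|S|/\Lambda^2\le6n/\Lambda$ arcs. Since Rule 1 did not apply, some node of $S$ has weight at least $1-2\xi-\Lambda^{-2}\ge1/2$ on edges inside $S$. Since Rule 2 did not apply, this forces $|S|\ge D/2$. Hence there are at most $4n\Lambda/D\le n$ such probes.

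Suppose that Rule 4(a) resolves for a block with $m$ rows. The level is then halved, which happens at most $\log W+1\le\Lambda$ times for each row. Thus $\sum m\le n\Lambda$, and these probes list at most $6n/\Lambda$ arcs. Again $m\ge D/2$, so there are at most $n$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:potential} and~\ref{lem:count}, the procedure stops after a number of steps polynomial in $n$ and $\Lambda$. Each step multiplies an entry of $X$ by a rational number of $\Oh(\Lambda)$ bits, if it changes the entry at all. So all numbers have polynomial length, and the procedure runs in polynomial time.

\medskip\noindent\emph{Encoding the answers.}
At most $n\Lambda D$ questions do not resolve, and at most $3n$ do. We record the lengths of the runs of non-resolving questions that lie before, between, and after the resolving ones. A length $g$ has a self-delimiting code of at most $2\log(g+1)+1$ bits. Pad the sequence with zeros to $3n+1$ runs. By concavity of the logarithm, the total length is at most
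\[
(3n+1)\bigl(2\log(1+\Lambda D)+1\bigr)=\Oh(n\log\Lambda).
\]
The lists take $\Oh(\Lambda)$ bits per arc and one terminating bit per list. By Lemma~\ref{lem:count}, this is $\Oh(n)$ bits.

\medskip\noindent\emph{Completing the tour.}
When no rule applies, all levels are zero, so $\cb_e=0$ for every live arc. Consequently, all cycle covers consisting of $F$ and live arcs have the same cost. Since $H$ is one of them, this cost is optimal. The algorithm computes one such cover $C$ by finding a perfect matching in each block.

It then processes the blocks one by one. For a block $B$ with $m$ rows, Lemma~\ref{lem:block} with $Z=0$ and (E2) show that Proposition~\ref{prop:tour}(b) applies to $B/C$, where $C$ is the current cover. The algorithm reads the corresponding $\Oh(m\log K)$ bits from $y$, computes a tour of $B/C$, and updates $C$ as in (E1). It does not need to know $X'$ for this. Over all blocks it reads $\Oh(n\log\Lambda)$ bits.

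Cycles only merge during this phase. At the end, all vertices that occur as a row or a column of one block lie on a common cycle. Every arc of $H$ is either fixed, and so belongs to $C$, or lies in a block. In both cases its endpoints lie on the same cycle of $C$. As $H$ is connected, $C$ is a tour, and it has minimum cost.

\medskip\noindent\emph{Other strings.}
On an arbitrary $y$, the algorithm rejects if it exceeds the polynomial time bound, if some step cannot be carried out, or if the result is not a tour of $G$. It ignores unread bits, so all certificates can be padded to the same length $\Oh(n\log\Lambda)=\Oh(n\log\log(nW))$.
\end{proof}

\section{Conclusion}

Approximate counts, guessed adaptively, reduce the certificate length for Hamiltonicity from $\Oh(\log n)$ to $\Oh(\log\log n)$ bits per vertex, while the verifier remains polynomial and deterministic.

The main open question is whether $\Oh(n)$ bits suffice. Our factor $\log\log n$ is the logarithm of the threshold $D$. This threshold is polylogarithmic because splitting along sparse cuts guarantees only a spectral gap of $1/\mathrm{polylog}(n)$. A linear bound by this route seems to require an exchange argument for blocks of constant degree and weak expansion.

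It would also be interesting to remove the dependence on $W$ from Theorem~\ref{thm:main}. Finally, does \textsc{Chromatic Number} have certificates of $o(n\log n)$ bits? Our proof relies on the integrality of bipartite matchings, and we know of no counterpart for partitions into independent sets.

\appendix
\section{Tours in expanders: remaining proofs}

We use the notation of Section~\ref{sec:tour}.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Since $|V\setminus U|\le\eps m/4$, the ratio $q'=t/|U|$ lies in $[q,\,q/(1-\eps/4)]$. First put each element of $U$ into $T$ independently with probability $q'$. The most likely size of $T$ is $t$, so $\Pr[|T|=t]\ge1/(m+1)$. Conditioned on this event, $T$ is uniform.

Each of $X(v,T)$ and $X(T,v)$ is a sum of independent terms from $[0,1/d]$, and its expectation lies in $[(1-\eps/4)q,\,q/(1-\eps/4)]$. Apply the Chernoff bounds with relative error $\eps/2$. The sum leaves $[(1-\eps)q,(1+\eps)q]$ with probability at most $2\exp(-\eps^2qd/24)$.

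Let $M_w$ be the column of $M$ indexed by $w$. Then $\|M[\cdot,T]\|^2=\|\sum_{w\in T}M_wM_w\T\|$. Each summand has norm at most $1/d$, and the expectation of the sum has norm at most $\mu=q\nu/(1-\eps/4)$. By Lemma~\ref{lem:chernoff} with $\delta=\eps/2$, the norm exceeds $(1+\eps)q\nu$ with probability at most $m\exp(-\eps^2q^2d/24)$.

We have $\eps^2q^2d\ge K^2$ and $m\le2^K$. So after conditioning on $|T|=t$, the total probability of failure is at most $(m+1)\cdot5m\cdot e^{-K^2/24}\le m^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Let $Y=X[S,T]/q$. Its line sums lie in $[1-\eps,1+\eps]$. Moreover, $Y-J=E[S,T]/q$, so $\|Y-J\|\le(1+\eps)\rho\le1-\frac1{2K}$. We verify the condition of Lemma~\ref{lem:flow} for $\lambda=1+20\eps K$.

Take $S'\subseteq S$ and $T'\subseteq T$ with $k=|S'|+|T'|-t>0$. By symmetry we may assume $|T'|\ge|S'|$. Then $a=t-|T'|$ is smaller than $t/2$, and $|S'|=k+a$. The line sums give
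\begin{equation}\label{eq:hall}
Y(S',T')\ge(1-\eps)(k+a)-(1+\eps)a=(1-\eps)k-2\eps a .
\end{equation}

Choose $S''\subseteq S'$ of size $a$, and put $\sigma=a/t$. The vectors $x=\mathbf 1_{S''}-\sigma\mathbf 1$ and $z=\mathbf 1_{T'}-(1-\sigma)\mathbf 1$ are orthogonal to $\mathbf 1$. Both have squared norm $\tau=\sigma(1-\sigma)t\ge a/2$. On the one hand, $x\T Yz=x\T(Y-J)z\ge-(1-\frac1{2K})\tau$. On the other hand,
\begin{align*}
x\T Yz&=Y(S'',T')-(1-\sigma)Y(S'',T)-\sigma Y(S,T')+\sigma(1-\sigma)Y(S,T)\\
&\le Y(S',T')-(1-3\eps)\tau .
\end{align*}
Hence $Y(S',T')\ge(\frac1{2K}-3\eps)\tau\ge\frac a{8K}$. Substituting this into \eqref{eq:hall} gives $(1-\eps)k\le(1+16\eps K)\,Y(S',T')$, and so $k\le\lambda Y(S',T')$.

By Lemma~\ref{lem:flow}, there is a convex combination $Y'\le\lambda Y$ of perfect matchings from $S$ to $T$. All of them use only arcs of $G_X$. One of them has cost at most $\ip{c[S,T]}{Y'}\le\lambda\ip{c[S,T]}{Y}$.
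\end{proof}

\end{document}
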